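# Supercritical dissipative wave equations: global regularity without symmetry, and finite-time blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_{tt}-\Delta u+|u_t|^{p-1}u_t=0$. We show that homogeneous Sobolev norms of order up to $2+\frac1{2p}$ decrease along the flow, beyond the order $2$ of Lions and Strauss. In three dimensions this gives global regularity for large data without symmetry when $3\le p<2+\sqrt3$, which covers the critical exponent and a supercritical range. We also show that global regularity fails in general: in high dimensions and for all large odd $p$, some real $C_c^\infty$ data blow up in finite time.

## 1. Introduction

We consider real solutions on $[0,\infty)\times\mathbb R^n$ of

$$u_{tt}-\Delta u+f(u_t)=0,\qquad f(v)=|v|^{p-1}v,\quad p>1,\qquad (u,u_t)|_{t=0}=(u_0,u_1).\tag{1}$$

Write $v=u_t$, $Du=(u_t,\nabla u)$ and $\alpha=1/(p-1)$. The symmetry $u\mapsto\pm\ell^{\alpha-1}u(\ell t,\ell x)$ preserves the $\dot H^{n/2-\alpha}$ norm of $Du$.

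### Previous results

Lions and Strauss [9] proved that data in $H^1\times L^2$ have a unique global weak solution with locally bounded energy and $u_t\in L^{p+1}_{t,x}$. It is continuous in $H^1\times L^2$, and regularity in $H^k\times H^{k-1}$ persists for $1\le k\le2$. When $n=3$, the bound at $k=2$ is critical for $p=3$ and supercritical for $p>3$.

Whether regularity with $k>2$ persists in critical and supercritical cases has remained open. For **radial** data in $\mathbb R^3$, persistence was proved by Todorova, Uğurlu and Yordanov [15] for $p=3$. Wakasa and Yordanov [16] extended this to all $p\ge3$, using a one-dimensional estimate of Haraux [4]. They describe the non-radial problem as completely open. I know of no later result on it, even for $p=3$, and of no example of blow-up from smooth data for (1).

### New results

**Theorem A (new monotone quantities).** *Let $n\ge1$, $p>1$ and $1\le s\le1+\frac1{2p}$. If $(u_0,u_1)\in H^{s+1}\times H^s$, the Lions–Strauss solution stays in $H^{s+1}\times H^s$, and $\|Du(t)\|_{\dot H^r}$ is nonincreasing for every $0\le r\le s$.*

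**Theorem B (global regularity without symmetry).** *Let $n=3$ and $3\le p<2+\sqrt3$. Every $(u_0,u_1)\in H^3\times H^2$ has a unique global solution with $(u,u_t)\in C([0,\infty);H^3\times H^2)$.*

1. *If $p>3$, then $\sup_t\|Du(t)\|_{H^2}<\infty$, and $\|D(u-u_+)(t)\|_{H^2}\to0$ for some free wave $u_+$.*
2. *If $p=3$, regularity in $H^k\times H^{k-1}$ persists for every integer $k\ge3$, so $C_c^\infty$ data have global $C^\infty$ solutions. Moreover $\|D(u-u_+)(t)\|_{H^1}\to0$ for some free wave $u_+$.*

**Theorem C (blow-up).** *There are $n_0,p_0$ with the following property. For every $n\ge n_0$ and every odd $p\ge p_0$, some real data in $C_c^\infty(\mathbb R^n)$ have a solution that is smooth on $[0,T_*)$, with $T_*<\infty$ and $\limsup_{t\uparrow T_*}\|u_t(t)\|_\infty=\infty$. For $n=n_0$ one can arrange*
$$0<\limsup_{t\uparrow T_*}\,(T_*-t)^{1/(p-1)}\|u_t(t)\|_\infty<\infty .$$

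The non-radial case $n=3$, $p\ge2+\sqrt3$ remains open. The numbers $n_0,p_0$ are large, and I have not computed them.

### Methods

Theorems A and B rest on an extension of the Stroock–Varopoulos inequality to orders above two. No differential operator of order above two is $L^q$-accretive for $q\ne2$ [7], and Li and Sire [8] give counterexamples for higher fractional orders. Nevertheless, for each $q=p+1$ there is an interval of fractional orders above two where positivity holds.

Blow-up is known for several conservative defocusing equations [14, 10]. For the real scalar wave equation it was recently proved using computer-assisted profiles [1] and imploding Euler flows [13]. Our mechanism is different. For large $p$ the damping acts only at the peak of a free wave. Trimming the peak emits a much shorter wave, which refocuses into a small copy of the original. The geometry that makes this possible comes from the Clifford systems of Ferus, Karcher and Münzner [2] and the associated foliations of Radeschi [11].

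### Standard tools

If $V$ is the time derivative of the free wave with the same data as $u$, then

$$v=V-W[f(v)],\qquad W[S](t)=\int_0^t\cos((t-t')|\nabla|)S(t')\,dt'.\tag{2}$$

We use the usual product and composition estimates in $L^\infty\cap\dot H^K$, and

$$\|f(v)\|_{H^m}\lesssim\|v\|_\infty^{p-1}\|v\|_{H^m},\tag{3}$$

valid for $0\le m\le2$ if $p\ge3$, and for all $m\ge0$ if $p$ is odd [12, Ch. 5]. Picard iteration gives local well-posedness in $H^3\times H^2(\mathbb R^3)$ for $p\ge3$, and for $C_c^\infty(\mathbb R^n)$ data when $p$ is odd. By (3) and Gronwall's inequality, these solutions continue as long as $\int\|v\|_\infty^{p-1}dt$ is finite.

## 2. A Stroock–Varopoulos inequality above order two

**Proposition 1.** *If $p>1$, $0\le s\le1+\frac1{2p}$ and $v\in C_c^\infty(\mathbb R^n)$ is real, then*
$$\int f(v)\,(-\Delta)^sv\,dx\ge0.\tag{4}$$

*Proof.* Since $|\xi|^{2s}=c\int_{S^{n-1}}|\xi\cdot\omega|^{2s}d\omega$, it suffices to treat $n=1$. Put $w=f(v)\in C^1_c$ and
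$$S(h)=\int\big(v(x+h)-v(x)\big)\big(w(x+h)-w(x)\big)dx,\qquad B=\int v'w'\,dx .$$
The cases $s=0,1$ are clear. For $0<s<1$, the integral in (4) is a positive multiple of $\int_0^\infty S(h)h^{-1-2s}dh\ge0$.

Now let $s=1+\sigma$ with $0<2\sigma\le1/p$. By Plancherel's theorem,

$$\int w\,(-\Delta)^sv=c_\sigma\int_0^\infty\frac{h^2B-S(h)}{h^{3+2\sigma}}\,dh,\qquad c_\sigma>0 .\tag{5}$$

We therefore need an upper bound for $S(h)$.

*Counting level crossings.* Let $g=f^{-1}$, so that $g'(\lambda)=p^{-1}|\lambda|^{-\beta}$ with $\beta=1-1/p$. For $a<b$,
$$(b-a)(g(b)-g(a))=\iint_{a<\lambda<\mu<b}\big(g'(\lambda)+g'(\mu)\big)\,d\lambda\,d\mu .$$
Hence $S(h)=\iint_{\lambda<\mu}(g'(\lambda)+g'(\mu))\,|X_{\lambda,\mu}|\,d\lambda\,d\mu$, where $X_{\lambda,\mu}$ is the set of $x$ such that both $\lambda$ and $\mu$ lie strictly between $w(x)$ and $w(x+h)$.

If $x\in X_{\lambda,\mu}$, then $[x,x+h]$ contains a component $I$ of $\{\lambda<w<\mu\}$ on which $w$ passes from one level to the other. For a given such $I$, the set of $x$ with $I\subset[x,x+h]$ has measure $(h-|I|)_+$. Also $\int_I|w'|\ge\mu-\lambda$. Summing over these disjoint intervals gives
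$$|X_{\lambda,\mu}|\le\int_{\{\lambda<w<\mu\}}\Big(\frac{h|w'|}{\mu-\lambda}-1\Big)_+dx .$$

Set $\kappa(a)=\int_a^1(c^{-1}-1)\,dc\ge0$, so that $\int_0^1\kappa=\frac12$. Integrating in $\lambda,\mu$ for fixed $x$ yields
$$S(h)\le h^2\int |w'|^2\int_0^1\kappa(a)\big[g'(w+ah|w'|)+g'(w-ah|w'|)\big]\,da\,dx .$$
Here and below the $x$-integral is over $\{w'\ne0\}$, where also $w\neq0$.

*Integrating in $h$.* Insert this bound and $B=\int g'(w)|w'|^2$ into (5), and substitute $y=ah|w'|/|w|$. With some $c>0$, we obtain

$$\int w\,(-\Delta)^sv\ \ge\ c\,A(\beta)\int|v|^{p-1-2\sigma}|v'|^{2+2\sigma}dx,\tag{6}$$

where
$$A(\beta)=\int_0^\infty\frac{2-|1+y|^{-\beta}-|1-y|^{-\beta}}{y^{1+2\sigma}}\,dy .$$
Fubini's theorem applies because $A(\beta)$ converges absolutely and the last integral in (6) is finite. Indeed, $p-1-2\sigma>-1$, and $\int|v|^{-\eta}|v'|^2<\infty$ for $0<\eta<1$. The latter follows by integrating $(|v|+\delta)^{-\eta}v'\cdot v'$ by parts and letting $\delta\downarrow0$.

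Finally, the inversion $z\mapsto1/z$ on $|z|>1$ gives
$$A(\beta)=\int_{\mathbb R}\frac{1-|z|^{-\beta}}{|1-z|^{1+2\sigma}}\,dz=\int_{-1}^1\frac{(1-|z|^\beta)(|z|^{2\sigma-1}-|z|^{-\beta})}{|1-z|^{1+2\sigma}}\,dz .$$
So $A(\beta)$ has the sign of $1-2\sigma-\beta$, which equals $1/p-2\sigma\ge0$. ∎

**Remark (sharpness).** Let $1+\frac1{2p}<s=1+\sigma<\frac32$ and $\gamma=(2s-1)/(p+1)$. On $\mathbb R$, let $v$ be $\operatorname{sgn}(x)|x|^\gamma$, smoothed in $|x|<1$ and cut off at scale $R$. For $2\le|x|\le R/2$,
$$(-\Delta)^\sigma v'=c|x|^{\gamma-1-2\sigma}\Big(A(1-\gamma)+O\big(|x|^{-\gamma}+(|x|/R)^{1-\gamma+2\sigma}\big)\Big).$$
The integral in (4) is therefore $c'A(1-\gamma)\log R+O(1)$ with $c'>0$. Since $\gamma<2\sigma$, it is negative for large $R$.

## 3. Proof of Theorem A

Let $\Pi_N$ be the Fourier projection onto $|\xi|\le N$. Solve
$$u^N_{tt}-\Delta u^N+\Pi_Nf(u^N_t)=0$$
with projected data. This is a locally Lipschitz ODE in $(\Pi_NL^2)^2$. By density, (4) holds for $v^N=u_t^N\in\bigcap_mH^m$. Hence
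$$\frac{d}{dt}\|Du^N\|_{\dot H^r}^2=-2\int f(v^N)(-\Delta)^rv^N\le0,\qquad0\le r\le s .$$

Thus $u^N$ is global, $Du^N$ is bounded in $L^\infty H^s$, and $v^N$ is bounded in $L^{p+1}_{t,x}$. The equation bounds $\partial_tv^N$ in $L^{(p+1)/p}_{\rm loc}H^{-m}$ for large $m$. By the Aubin–Lions lemma, a subsequence of $v^N$ converges almost everywhere to some $v$. Then $f(v^N)\rightharpoonup f(v)$ in $L^{(p+1)/p}$.

The limit is a weak solution in the uniqueness class, so it is the Lions–Strauss solution. Lower semicontinuity and continuity in the energy space give $\|Du(t)\|_{\dot H^r}\le\|Du(0)\|_{\dot H^r}$ for all $t$. Restarting at an arbitrary time gives monotonicity. ∎

## 4. Proof of Theorem B

Let $u$ be the maximal $H^3\times H^2$ solution and put $s=1+\frac1{2p}$. Theorem A and the energy identity give, on its lifespan,
$$\|Du\|_{L^\infty H^s}+\|v\|_{L^{p+1}_{t,x}}\le M<\infty .$$
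Put $q_0=p-1$ if $p>3$, and $q_0=5/2$ if $p=3$. Then $2<q_0<p+1$ and
$$\tfrac32-\tfrac1{q_0}<s .$$
For $p>3$ this inequality reads $p^2-4p+1<0$, that is, $p<2+\sqrt3$.

Let $I$ be a compact interval in the lifespan, with $|I|\le1$ if $p=3$. Set
$$X=\|v\|_{L^{q_0}(I;L^\infty)},\qquad\eta=\|v\|_{L^{p+1}(I\times\mathbb R^3)}.$$
By (3), $\|f(v)\|_{L^1(I;H^s)}\lesssim MX^{p-1}$. Let $v_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood–Paley pieces of $v$. For $2<q<q_0$, the Strichartz estimates [3, 6] and Bernstein's inequality give
$$\|v_N\|_{L^q(I;L^\infty)}\lesssim N^{\frac32-\frac1q-s}M(1+X^{p-1}),\qquad\|v_N\|_{L^{p+1}(I;L^\infty)}\lesssim N^{\frac3{p+1}}\eta .$$

Interpolate, with $\frac1{q_0}=\frac{1-\vartheta}q+\frac\vartheta{p+1}$. If $q$ is close to $q_0$, then $\vartheta>0$ is small and the resulting power of $N$ is negative. Summing in $N$ gives
$$X\le C\eta^\vartheta\big[M(1+X^{p-1})\big]^{1-\vartheta}.$$
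By continuity in the right endpoint of $I$, we get $X\le1$ whenever $\eta\le\eta_0(M)$.

Subdividing the lifespan gives $\int_0^t\|v\|_\infty^{p-1}\le C(M)$ if $p>3$, and the bound $C(M)(1+t)$ if $p=3$. Global existence and persistence of regularity follow from (3) and Gronwall's inequality.

If $p>3$, we also get $Du\in L^\infty H^2$ and $f(v)\in L^1H^2$, which implies scattering. If $p=3$, then $f(v)\in L^{4/3}_{t,x}$. By the dual Strichartz estimate, $\int_0^te^{\pm it'|\nabla|}f(v)\,dt'$ converges in $\dot H^{-1/2}$ as $t\to\infty$. It is bounded in $H^{7/6}$ by Theorem A, so it converges in $H^1$. ∎

## 5. A free wave that peaks on a large submanifold

We now prepare the proof of Theorem C. Let $n$ be a multiple of $2^{12}$.

### 5.1 Geometry

Choose real symmetric $n\times n$ matrices $P_1,\dots,P_{12}$ with $P_iP_j+P_jP_i=2\delta_{ij}$. For example, take
$$P_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\mathrm{Id}.$$
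Put $P_e=\sum e_iP_i$. If $|e|=1$, then $P_e$ is an involution whose eigenspaces $E_\pm(e)$ have dimension $n/2$. They are exchanged by $P_{e'}$ for any unit $e'\perp e$. Define
$$\pi(x)=(P_ix\cdot x)_{i=1}^{12}=(\pi'(x),\pi''(x))\in\mathbb R^6\times\mathbb R^6 .$$
Then $|\pi(x)|\le|x|^2$. Let
$$\Sigma_+=\{\omega\in S^{n-1}:|\pi'(\omega)|=1\},\qquad\Sigma_-=\{\omega\in S^{n-1}:|\pi''(\omega)|=1\}.$$
These sets are disjoint. Everything said about $\Sigma_+$ applies to $\Sigma_-$ after exchanging the two groups of matrices.

The set $\Sigma_+$ is the bundle over $e\in S^5\subset\mathbb R^6\times0$ whose fibre is the unit sphere of $E_+(e)$. Its dimension is
$$d=n/2+4 .$$
At $\omega$, with $e=\pi(\omega)$, its tangent space is
$$(E_+(e)\cap\omega^\perp)\oplus\{P_{e'}\omega:e'\in\mathbb R^6\times0,\ e'\perp e\},$$
and $d\pi(P_{e'}\omega)=2e'$. By the coarea formula, the normalized volume $\mu_+$ on $\Sigma_+$ is obtained by choosing $e$ uniformly and then $\omega$ uniformly in the fibre. The volumes of $\Sigma_+$ and $\Sigma_-$ agree. Put $\mu=\mu_+-\mu_-$.

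For unit $x$, the projection of $x$ onto $E_+(e)$ has squared length $(1+e\cdot\pi(x))/2$. Since $(1-|e_1|)^{-1/2}$ is integrable on $S^5$, we conclude:

$$\text{under }\mu_\pm,\ x\cdot\omega\text{ has a density bounded uniformly over }|x|=1.\tag{7}$$

The normal space of $\Sigma_+$ at $\omega$ is $\mathbb R\omega\oplus N_1\oplus N_2$, where
$$N_1=\operatorname{span}(P_7\omega,\dots,P_{12}\omega),\qquad N_2=\{z\in E_-(e):z\perp P_{e'}\omega\text{ for all }e'\perp e\}.$$
If $x=y_0\omega+z_1+z_2$ with $z_i\in N_i$ and $|z_i|=|y_i|$, then

$$|x|=|y|,\qquad|\pi'(x)|=|y_0^2-y_1^2-y_2^2|,\qquad|\pi''(x)|=2|y_0y_1|.\tag{8}$$

Fixing $\omega$ and unit vectors in $N_1,N_2$ gives a three-dimensional *slice* with coordinates $y=(y_0,y_1,y_2)$. Solving (8) shows that the slice realizes every nonnegative triple $(|x|,|\pi'|,|\pi''|)$ with $|\pi'|^2+|\pi''|^2\le|x|^4$.

Call a function *admissible* if it depends on $x$ only through this triple and changes sign when $|\pi'|$ and $|\pi''|$ are exchanged. Such a function vanishes at $x=0$. It is determined by its restriction to the slice, which is even in $y_1$ and in $y_2$.

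**Lemma 2.** *The free wave flow, and the flow of (1) for odd $p$, preserve admissibility of $C_c^\infty$ data.*

*Proof.* Put $R=|x|^2$, $A=|\pi'|^2$ and $B=|\pi''|^2$. From $\nabla\pi_i\cdot\nabla\pi_j=4\delta_{ij}R$ and $\Delta\pi_i=0$ we get
$$\Delta A=48R,\qquad|\nabla A|^2=16RA,\qquad\nabla R\cdot\nabla A=8A,\qquad\nabla A\cdot\nabla B=0,$$
and likewise for $B$. So $\Delta$ preserves the polynomials in $R,A,B$ that are antisymmetric in $A,B$.

Convolution with a radial $C_c^\infty$ kernel acts on polynomials as a series in $\Delta$. By Stone–Weierstrass, it therefore preserves continuous admissible functions. By mollification, convolution with a compactly supported radial distribution preserves smooth admissible functions. The wave propagators are of this form, and Picard iteration finishes the proof. ∎

### 5.2 The profile

Let $\mathbf E$ denote the average over $\lambda>0$ with density proportional to $\lambda^{(n-1)/2}e^{-(n-1)\lambda^2/4}$. Define

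$$\Phi(t,x)=C_n\,\mathbf E\int\cos\big(\lambda(t+x\cdot\omega)-\tfrac\pi4\big)\,d\mu(\omega)=C_n\,\mathbf E\big[\cos(\lambda t-\tfrac\pi4)\,\widehat\mu(\lambda x)\big].\tag{9}$$

Then $\Phi=U_t$ for a free wave $U=\int g(t+x\cdot\omega)\,d\mu$, where $g(\xi)=C_n\mathbf E[\lambda^{-1}\sin(\lambda\xi-\frac\pi4)]$. The function $g$ and all its derivatives are integrable and vanish at infinity. By (7), $U$ and its derivatives are $O(1/|x|)$ uniformly in $t$. In particular, $\Phi\to0$ as $|t|+|x|\to\infty$.

**Lemma 3.** *The functions $U,\Phi$ are admissible. If $n$ is large, there are $C_n,t_0,r_0>0$ such that $\Phi=\pm1$ on $\{t_0\}\times r_0\Sigma_\pm$ and $|\Phi|<1$ elsewhere. On the slice, the maximum at $(t,y)=(t_0,r_0,0,0)$ is nondegenerate.*

*Proof.* Let $\psi_n(z)$ be the mean of $\cos(\sqrt{nz}\,\omega_1)$ over $S^{n/2-1}$. Let $\langle\cdot\rangle$ denote the mean over $e\in S^5$. Then
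$$\widehat\mu(\sqrt{2n}\,x)=\big\langle\psi_n(|x|^2+e_1|\pi'|)-\psi_n(|x|^2+e_1|\pi''|)\big\rangle ,$$
which proves admissibility. Let $J_n(y)$ be the restriction of this function to the slice.

The density of $\sqrt{n/2}\,\omega_1$ tends in $L^1$ to the standard Gaussian, so $\psi_n(z)\to e^{-z}$ uniformly on $[0,\infty)$. Each derivative of $J_n$ is bounded uniformly in $n$, because each moment of $\sqrt n\,\omega_1$ is. Hence, uniformly with all derivatives,
$$J_n\to J=e^{-|y|^2}\big[I(y_0^2-y_1^2-y_2^2)-I(2y_0y_1)\big],\qquad I(z)=\langle\exp(ze_1)\rangle .$$
The function $I$ is even and strictly increasing on $[0,\infty)$, and $J$ vanishes at infinity.

*The maximum in space.* By antisymmetry it suffices to work in
$$Y=\{y_0\ge0,\ y_0^2-y_1^2-y_2^2\ge2y_0|y_1|\}.$$
There
$$0\le J\le e^{-|y|^2}\big[I(|y|^2-2y_1^2-2y_2^2)-1\big],$$
with equality on the right when $y_1=y_2=0$. For $m(z)=e^{-z}(I(z)-1)$ we have
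$$e^zm'(z)=1-\langle(1-e_1)\exp(ze_1)\rangle .$$
This function is strictly concave, vanishes at $0$ with slope $1/6$, and tends to $-\infty$ as $z\to\infty$. It therefore has exactly one positive zero, which is simple. So $J|_Y$ has a unique maximum point $y^*=(y_0^*,0,0)$, which is interior and nondegenerate.

*The maximum in time.* Let $\Psi_n(t,y)=\mathbf E[\cos(\lambda t-\frac\pi4)J_n(\lambda y)]$, and let $(t_n,y_n)$ maximize $|\Psi_n|$ on $\mathbb R\times Y$. Since $\lambda$ concentrates at $1$, we have $\Psi_n\to\cos(t-\frac\pi4)J$ in $C^2_{\rm loc}$, and $|\Psi_n|\le|J|+o(1)$ uniformly. Thus $y_n\to y^*$.

Multiply the law of $\lambda$ by $J_n(\lambda y_n)$ and normalize it to a signed measure $\nu_n$ of mass one. Let $m_n$ be its mean, and put
$$\phi_n(\tau)=\int e^{i\tau\sqrt n(\lambda-m_n)}d\nu_n .$$
The $\nu_n$-density of $\sqrt n(\lambda-1)$ converges pointwise to the standard Gaussian and has a Gaussian majorant. Hence $m_n=1+o(n^{-1/2})$, and $\phi_n\to e^{-\tau^2/2}$ uniformly with all derivatives. Also $\phi_n(0)=1$ and $\phi_n'(0)=0$.

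Now $\Psi_n(t,y_n)$ is a positive multiple of
$$\operatorname{Re}\big[e^{i(m_nt-\pi/4)}\phi_n(t/\sqrt n)\big].$$
At $t=\pi/(4m_n)$ this equals $1-(\pi^2/32+o(1))/n$, so its modulus at $t_n$ is at least that large. This first forces $t_n/\sqrt n\to0$. Then $|\phi_n(t_n/\sqrt n)|=1-(\frac12+o(1))t_n^2/n$, which gives $|t_n|\le\pi/4+o(1)$. Finally $|\cos(t_n-\pi/4)|\to1$, so $t_n\to\pi/4$.

For large $n$, the function $\Psi_n$ is positive and uniformly concave on a fixed neighbourhood of $(\pi/4,y^*)$. Its maximum point is therefore unique and nondegenerate. By evenness, it has $y_1=y_2=0$. ∎

## 6. Proof of Theorem C

Fix $n=n_0$ as in Lemma 3. Set
$$T=t_0+r_0+1,\qquad L=r_0+T+1,\qquad\mathcal D=[0,T]\times\{|x|\le L\},$$
$$\theta_0=\sup\{|\Phi(t,x)|:\ t\le0\text{ or }t\ge t_0+r_0/2\text{ or }|x|\ge L\}<1,\qquad\theta=\tfrac12(1+\theta_0).$$

We choose $\varepsilon>0$ small, then a large integer $K$ with $\varepsilon K\ge n+10$, and then $p$ large and odd. Put
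$$h=p^{-1/2},\qquad\rho=h^{1-\varepsilon},\qquad\Lambda=h^{-1-\varepsilon}.$$
Implicit constants are independent of $p$ and of the data. We write $A\lessapprox B$ for $A\lesssim h^{-C\varepsilon}B$, where $C$ depends **only on $n$**. The norm
$$\|F\|_*=\|F\|_{L^\infty(\mathbb R^n)}+h^K\|F\|_{\dot H^K(\mathbb R^n)}$$
satisfies $\|F_1F_2\|_*\lesssim\|F_1\|_*\|F_2\|_*$.

The estimates below implement the following balance. A peak of height $a$ produces a source of size $a^p$ and width $h$. The source changes the peak by about $ha^p$, and refocuses with amplitude about $a^ph^{-7/2}$. When this amplitude is $1$, the change $h^{9/2}$ is much smaller than $1/p$. So the source can be computed from the free wave.

### 6.1 Prepared data

Call admissible $C_c^\infty$ data *prepared* if, with $V$ as in (2),

- **(P1)** $\|Du(0)\|_{\dot H^K}\le h^{-n}$;
- **(P2)** $|V-\Phi|\le h^{1/4}$ on $\mathcal D$;
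- **(P3)** $|V|\le\theta$ on $([0,T]\times\mathbb R^n)\setminus\mathcal D$.

By (P1) and (P2), $\|V-\Phi\|_{H^K(\mathcal D)}\lesssim h^{-n}$. For large $K$, interpolation with (P2) and Sobolev embedding give $\|V-\Phi\|_{C^3(\mathcal D)}\lesssim h^{1/5}$.

By Lemma 3 and evenness on the slice, $|V|$ attains its maximum $a=1+o(1)$ over $[0,T]\times\mathbb R^n$ exactly on
$$\mathcal M=\{t_*\}\times r_*(\Sigma_+\cup\Sigma_-),\qquad(t_*,r_*)=(t_0,r_0)+o(1).$$
Let $\delta(t,x)$ be the distance to $\mathcal M$. Then

$$|V|\le a-c\min(1,\delta)^2,\qquad V=Q+O(\delta^3)\ \text{ near }\mathcal M.\tag{10}$$

Here $Q=\pm ae^{-q}$ near $\{t_*\}\times r_*\Sigma_\pm$, and in the normal coordinates of (8),
$$q=q_0(t-t_*,y_0-r_*)+c_1|z_1|^2+c_2|z_2|^2 .$$
The quadratic form $q$ is within $o(1)$ of a fixed positive definite form. By admissibility, its coefficients do not depend on $\omega$ or on the sign. The quantities $a,t_*,r_*,q$ depend continuously on the data.

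Let $\chi$ be a smooth cutoff at scale $\rho$, equal to $1$ for $\delta\le\rho$ and to $0$ for $\delta\ge2\rho$. Put
$$G=\chi Q^p,\qquad t_1=t_*+r_*,\qquad\mathcal F=\{|t-t_1|+|x|\le h^{3/4}\}.$$
Since $q\gtrsim\delta^2$ and $|\nabla q|\lesssim\delta$, we have $|\nabla^mG|\lesssim a^ph^{-m}$. Thus $\|G(t)\|_*\lesssim a^p$.

### 6.2 The emitted wave

**Lemma 4.** *Let $S$ be supported in $\{\delta\le2\rho\}$, with $\sup_t\|S(t)\|_*\lesssim h^{7/2}$. Then for $0\le t\le T$:*

**(a)** $|W[S]|\lessapprox(\rho+|t-t_*|)^{9/2}$.

**(b)** $|W[S]|\lessapprox h^{1/(10n)}$ *outside $\mathcal F$.*

**(c)** *There are positive continuous functions $\Gamma,\ell_0$ of $(r_*,q)$, independent of $p$, with the following property. Put*
$$b=\Gamma a^ph^{-7/2},\qquad\ell=\ell_0h .$$
*If $b\le2$, then on $\mathcal F$*
$$\Big|W[G](t,x)-b\,\Phi\Big(\frac{t-t_1}\ell,\frac x\ell\Big)\Big|\lessapprox h^{1/2}.$$

*Proof.* Take $\varphi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Inserting $\varphi(|\nabla|/\Lambda)$ into $W[S]$ causes a uniform error $O(\Lambda^{n/2-K}h^{-K})=O(h^{10})$.

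Let $\mathcal K(\tau,z)$ be the kernel of $\cos(\tau|\nabla|)\varphi(|\nabla|/\Lambda)$, for $0\le\tau\le T$. Then $|\mathcal K|\lesssim\Lambda^n$. By finite propagation speed and $\Lambda\rho=h^{-2\varepsilon}$, the kernel is smaller than any power of $h$ when $|z|\ge\tau+\rho$.

Since $8\mid n$, stationary phase [5, §7.7] gives
$$\int_{S^{n-1}}e^{ir\omega_1}d\omega=c\,r^{-(n-1)/2}\big[\cos(r+\tfrac\pi4)+O(1/r)\big],\qquad c>0 .$$
Consequently, with $c_n>0$,

$$\mathcal K(\tau,z)=c_n\Lambda^{\frac{n+1}2}|z|^{-\frac{n-1}2}\Big[F\big(\Lambda(|z|-\tau)\big)+O\big((\Lambda|z|)^{-1}\big)\Big],\tag{11}$$

where
$$F(\xi)=\int_0^\infty\cos(\lambda\xi+\tfrac\pi4)\,\lambda^{\frac{n-1}2}\varphi(\lambda)\,d\lambda .$$
The function $F$ is Lipschitz and $O((1+|\xi|)^{-1})$. The term $F(\Lambda(|z|+\tau))$ has been absorbed in the error. In particular,
$$|\mathcal K|\lesssim\Lambda^{\frac{n+1}2}(|z|+\Lambda^{-1})^{-\frac{n-1}2}H(\tau,z),\qquad H=\frac1{1+\Lambda\big||z|-\tau\big|}+\frac1{1+\Lambda|z|}.$$

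This majorant changes by a factor $\lessapprox1$ when $(\tau,z)$ moves by $O(\rho)$. Since $d=n/2+4$, we also have $h^{7/2}\rho^{n+1-d}\Lambda^{(n+1)/2}\lessapprox1$. Integrate in the directions normal to $\mathcal M$. With $z=x-r_*\omega$ and $\tau=t-t_*$, this gives

$$|W[S]|\lessapprox h^{10}+\int_{|z|\le|\tau|+5\rho}|z|^{-\frac{n-1}2}H(\tau,z)\,d|\mu|(\omega).\tag{12}$$

**(a)** Balls of radius $r$ have $|\mu|$-measure $O(r^d)$. Hence $\int_{|z|\le r}|z|^{-(n-1)/2}d|\mu|\lesssim r^{9/2}$, and (a) follows from $H\le2$.

**(b)** Put $\eta=h^{1/(10n)}$. The part of the integral in (12) with $|z|\le\eta$ is $O(\eta)$. On the rest, $H\lesssim h^{1/8}$ except on the set
$$Z=\{\omega:\big||z|-\tau\big|\le h^{7/8}\}.$$
If $|x|<h^{3/4}/3$ and $(t,x)\notin\mathcal F$, then $\big||z|-\tau\big|\ge|t-t_1|-|x|\ge h^{3/4}/3$, so $Z$ is empty. If $|x|\ge h^{3/4}/3$, use $|z|^2=|x|^2+r_*^2-2r_*x\cdot\omega$ and (7) to get $|\mu|(Z)\lesssim h^{7/8}/|x|\lesssim h^{1/8}$. The remaining part is therefore $O(\eta^{-n/2}h^{1/8})=O(\eta)$.

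**(c)** Let $(t,x)\in\mathcal F$, and let $(t',x')\in\operatorname{supp}G$ with $x'=y_0\omega+z_1+z_2$. Then $|x-x'|=y_0-x\cdot\omega+O(h^{3/2})$. Put
$$\vartheta=(t'-t_*)+(y_0-r_*),\qquad\xi=t-t_1+x\cdot\omega .$$
By (11),
$$\mathcal K(t-t',x-x')=c_nr_*^{-\frac{n-1}2}\Lambda^{\frac{n+1}2}\big[F(\Lambda(\vartheta-\xi))+O(\Lambda h^{3/2})\big].$$
The volume element is $dx'=r_*^d(1+O(\rho))\,d\mathrm{vol}(\omega)\,dy_0\,dz_1\,dz_2$. Since $\Lambda^{(n+1)/2}\iint|G|\lessapprox1$, these errors contribute $\lessapprox h^{1/2}$.

In the remaining Gaussian integral over the normal variables, removing $\chi$ costs less than any power of $h$. The weight $e^{-q/h^2}$ has mass $c(q)h^{n+1-d}$. Under this weight, $\vartheta$ is a centred Gaussian of variance $\varsigma^2h^2$, where $\varsigma=\varsigma(q)>0$ is independent of $\omega$. The main term is thus
$$c(r_*,q)\,a^ph^{n+1-d}\int\!\!\int_0^\infty\cos(\lambda\xi-\tfrac\pi4)\,\lambda^{\frac{n-1}2}e^{-\varsigma^2h^2\lambda^2/2}\varphi(\lambda/\Lambda)\,d\lambda\,d\mu(\omega).$$
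Removing $\varphi$ again costs less than any power of $h$. Take $\ell=\varsigma h\sqrt{2/(n-1)}$, rescale $\lambda$ by $1/\ell$, and compare with (9). The resulting power of $h$ is $n+1-d-\frac{n+1}2=-\frac72$. ∎

### 6.3 One step of the cascade

**Proposition 5.** *Suppose the data are prepared and $|b-1|\le h^{3/10}$. Then the solution is smooth on $[0,t_1]$, with $|v|\le2$ and $\|v(t_*)\|_\infty\ge\frac12$. The rescaled solution*
$$\tilde u(t,x)=-\ell^{\alpha-1}u(t_1+\ell t,\ell x)$$
*has admissible $C_c^\infty$ data at $t=0$ that satisfy (P1), (P3) and*

$$|\tilde V-b\Phi|\le h^{1/3}\quad\text{on }\mathcal D.\tag{13}$$

*Proof.* The hypothesis gives $a^p\asymp h^{7/2}$, so $a<1$. Write
$$v^p=G+S_1+S_2,\qquad S_1=\chi(v^p-Q^p),\qquad S_2=(1-\chi)v^p .$$
Suppose the solution is smooth on $[0,\bar t\,]$, with $\bar t\le t_1$, and that for $0\le t<\bar t$

$$\|S_1(t)\|_*\le h^4,\qquad\|S_2(t)\|_\infty+\|S_2(t)\|_{\dot H^K}\le h^{10}.\tag{14}$$

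This assumption is vacuous for $\bar t=0$. We will improve both bounds on $[0,\bar t\,]$.

*Consequences of (14).* On $[0,T]$ define
$$w=-W\big[G+\mathbf 1_{[0,\bar t)}(S_1+S_2)\big],$$
so that $v=V+w$ up to time $\bar t$. Finite propagation speed and Sobolev embedding on balls show that $S_2$ contributes $O(h^{10})$ to $w$, uniformly. The energy estimate and Lemma 4 give

$$h^K\|w\|_{\dot H^K}\lessapprox h^{9/2},\qquad|w|\lessapprox(\rho+|t-t_*|)^{9/2},\qquad|w|\lessapprox h^{1/(10n)}\ \text{ off }\mathcal F.\tag{15}$$

Since $V(t,0)=0$, we have $V=O(h^{3/4})$ on $\mathcal F$. Apply Lemma 4(c) to $G$, and Lemma 4(a) to $h^{-1/2}\mathbf 1_{[0,\bar t)}S_1$. This gives

$$\Big|V+w+b\,\Phi\Big(\frac{t-t_1}\ell,\frac x\ell\Big)\Big|\lessapprox h^{1/2}\quad\text{on }\mathcal F.\tag{16}$$

Off $\mathcal F$ and for $\delta\ge\rho$, (15) gives
$$|w|\lessapprox\min(\delta^{9/2},h^{1/(10n)})\le h^{1/(18n)}\min(1,\delta)^2 .$$
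On $\mathcal F\cap\{t\le t_1\}$, (16) gives $|V+w|\le\theta_0+o(1)$. Combining these bounds with (10), we find for small $\varepsilon$ that on $[0,\bar t\,]$

$$|v|\le2\ \text{ everywhere},\qquad|v|\le1-c\rho^2\ \text{ where }\delta\ge\rho.\tag{17}$$

Also $\|v\|_{\dot H^K}\lesssim h^{-K}$.

*Improving the bound on $S_2$.* By (17), $S_2=(1-\chi)\psi(v)$, where $\psi(z)$ is $z^p$ smoothly cut off between $|z|=1-c\rho^2$ and $|z|=1-c\rho^2/2$. Since $p\rho^2=h^{-2\varepsilon}$,
$$\|\psi\|_{C^K}\lesssim h^{-2K}\exp(-c'h^{-2\varepsilon}).$$
By the composition and product estimates, $\|S_2\|_\infty+\|S_2\|_{\dot H^K}$ is smaller than any power of $h$.

*Improving the bound on $S_1$.* Only the times $|t-t_*|\le2\rho$ matter. At these times (15) gives $\|w\|_*\lessapprox h^{9/2}$. Let $\tilde\chi$ be a cutoff at scale $\rho$ that equals $1$ on $\operatorname{supp}\chi$ and is supported in $\{\delta\le3\rho\}$. Set
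$$R=\tilde\chi\,\frac{v-Q}Q=\Big(\frac{\tilde\chi}QV-\tilde\chi\Big)+\frac{\tilde\chi}Q\,w .$$
By (10), (P1) and the product estimate,
$$\|R\|_*\lesssim\rho^3+(h/\rho)^K+h^{K-n}+\|w\|_*\lessapprox h^3 .$$
So $p\|R\|_*\lessapprox h$. Since $S_1=G\,((1+R)^p-1)$, the binomial expansion gives
$$\|S_1\|_*\lesssim h^{7/2}\big(e^{Cp\|R\|_*}-1\big)\lessapprox h^{9/2}.$$

Both bounds in (14) are strictly improved. Since $|v|\le2$, continuity and the continuation criterion let us take $\bar t=t_1$. The lower bound at time $t_*$ follows from (15).

*The new data.* Admissibility follows from Lemma 2. The energy estimate gives $\|Du(t_1)\|_{\dot H^K}\lesssim h^{-K}$, so
$$\|D\tilde u(0)\|_{\dot H^K}\lesssim\ell^{K-n/2}h^{-K}\lesssim h^{-n/2}.$$
This proves (P1). The source defining $w$ vanishes after time $t_1$, so
$$\tilde V(t,x)=-\ell^\alpha(V+w)(t_1+\ell t,\ell x),\qquad0\le t\le T.$$
Since $\alpha\sim h^2$ and $\ell\asymp h$, we have $1-h\le\ell^\alpha\le1-h^2$. The rescaling maps $\mathcal D$ into $\mathcal F$, so (16) gives (13).

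For (P3), take $(t,x)\notin\mathcal D$ with $0\le t\le T$, and consider its image $(t_1+\ell t,\ell x)$. There are three cases.

- If the image is in $\mathcal F$, then (16) gives $|\tilde V|\le\theta_0+o(1)$.
- If it is in $\mathcal D\setminus\mathcal F$, then (P2), (15) and $t_1\ge t_0+r_0/2$ give the same bound.
- If it is outside $\mathcal D$, then $G$ and $S_1$ do not contribute, by finite propagation speed. Hence $|\tilde V|\le(1-h^2)(\theta+Ch^{10})\le\theta$. ∎

### 6.4 Infinitely many steps

Call a continuous path of prepared data on a compact interval *good* if $|b-1|\le h^{3/10}$ along it and $b$ takes the two values $1\pm h^{3/10}$ at its ends.

Suppose a path of prepared data has $a\le1-\frac12h^{3/10}$ at one end and $a\ge1$ at the other. Since $b=\Gamma a^ph^{-7/2}$ and $p=h^{-2}$, we have $b<\frac12$ at the first end and $b>2$ at the second. Such a path therefore contains a good subpath.

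*A first good path.* Consider the data
$$\beta\,\big(\zeta U(0),\zeta\Phi(0)\big),\qquad|\beta-1|\le h^{3/10},$$
where $\zeta$ is a radial cutoff at a large radius independent of $p$. Recall that $U$ and its derivatives vanish at spatial infinity. So if the radius is large enough, $V=\beta\Phi$ on $\mathcal D$ and $|V-\beta\Phi|\le(\theta-\theta_0)/2$ on $[0,T]\times\mathbb R^n$. For large $p$ these data are prepared, with $a=\beta$. The path therefore contains a good subpath.

*Iteration.* Apply Proposition 5 along a good path. The new data depend continuously on the parameter. They are prepared, because $h^{3/10}+h^{1/3}\le h^{1/4}$. By (13), their maximum $\tilde a$ satisfies $|\tilde a-b|\le h^{1/3}$. So the new path again contains a good subpath.

We obtain nested compact intervals of the original parameter $\beta$. For $\beta$ in their intersection, Proposition 5 applies infinitely many times.

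Let $L_j$ be the product of the first $j$ scale factors $\ell$. Then $L_{j+1}\le ChL_j$, and stage $j$ lasts at most $TL_j$ in the original time. The stages accumulate at a finite time $T_*$, and $u$ is smooth on $[0,T_*)$. Throughout stage $j$,
$$T_*-t\le2TL_j,\qquad\|u_t(t)\|_\infty\le2L_j^{-\alpha}.$$
At the peak time of stage $j$,
$$T_*-t\ge\tfrac12r_0L_j,\qquad\|u_t(t)\|_\infty\ge\tfrac12L_j^{-\alpha}.$$
This proves Theorem C for $n=n_0$.

For $n>n_0$, multiply the data by a cutoff in the additional variables that equals $1$ on a ball of radius $T_*+1$. By finite propagation speed, the new solution agrees with $u$ where those variables vanish, as long as both are smooth. Its lifespan is therefore at most $T_*$, and the continuation criterion shows that $u_t$ becomes unbounded. ∎

## References

1. M. Cadiot, A. D. Ionescu, S. Palasek, *Finite-time blow-up for the real-valued defocusing energy-supercritical NLW*, arXiv:2610.06678.
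2. D. Ferus, H. Karcher, H. F. Münzner, *Cliffordalgebren und neue isoparametrische Hyperflächen*, Math. Z. 177 (1981).
3. J. Ginibre, G. Velo, *Generalized Strichartz inequalities for the wave equation*, J. Funct. Anal. 133 (1995).
4. A. Haraux, *$L^p$ estimates of solutions to some non-linear wave equations in one space dimension*, Int. J. Math. Model. Numer. Optim. 1 (2009).
5. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
6. M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
7. M. Langer, V. Maz'ya, *On $L^p$-contractivity of semigroups generated by linear partial differential operators*, J. Funct. Anal. 164 (1999).
8. D. Li, Y. Sire, *Remarks on the Bernstein inequality for higher order operators and related results*, arXiv:2109.07952.
9. J.-L. Lions, W. A. Strauss, *Some non-linear evolution equations*, Bull. Soc. Math. France 93 (1965).
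10. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On blow up for the energy super critical defocusing nonlinear Schrödinger equations*, Invent. Math. 227 (2022).
11. M. Radeschi, *Clifford algebras and new singular Riemannian foliations in spheres*, Geom. Funct. Anal. 24 (2014).
12. T. Runst, W. Sickel, *Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations*, de Gruyter, 1996.
13. F. Shao, D. Wei, Z. Zhang, *On blow-up for the supercritical defocusing nonlinear scalar wave equation*, arXiv:2610.19757.
14. T. Tao, *Finite-time blowup for a supercritical defocusing nonlinear wave system*, Anal. PDE 9 (2016).
15. G. Todorova, D. Uğurlu, B. Yordanov, *Regularity and scattering for the wave equation with a critical nonlinear damping*, J. Math. Soc. Japan 61 (2009), 625–649.
16. K. Wakasa, B. Yordanov, *Global regularity for supercritical nonlinear dissipative wave equations in 3D*, arXiv:1606.06886.
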